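\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hull}{hull}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}

\title[Sharpness of the depinning transition]{Sharpness of the depinning transition for anisotropic curvature flow through random obstacles}
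\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Anisotropic curvature flow; random forcing; pinning; sharp phase transition; Wulff shape; stochastic homogenization.}
\subjclass[2020]{35B27, 35B40, 35D40, 53E10, 60K35}

\begin{abstract}
We study planar fronts moving by anisotropic curvature and a constant driving force through a Poisson field of obstacles of arbitrary strength and density. We prove that there is a single critical force. Below it every front is pinned, and the depth of penetration has an exponential tail. Above it every sufficiently large bounded set grows linearly in time and, after rescaling, converges to a deterministic Wulff shape. In particular, there is no interval of forces for which a flat front is unpinned but has zero velocity. In the isotropic case we deduce that, for all but countably many supercritical forces, the flow homogenizes to a motion with constant positive normal velocity. The total forcing term is allowed to change sign, and the front is not assumed to be a graph.
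\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General discussion}
A curve which moves by its curvature and by a force depending on the position is a basic model for a dislocation line, or a domain wall, in a material with impurities. Bulanyi and Ruffini \cite{BR} obtain anisotropic flows of this kind as limits of threshold dynamics. Following Ishii, Pires and Souganidis \cite{IPS}, they also show that a large set approaches an expanding Wulff shape when the forcing term is a positive constant. We ask what becomes of this statement when the forcing term is random and changes sign. The answer expected in physics \cite{Kardar} is that there is one critical driving force, below which the front is pinned and above which it moves with positive velocity.

Let us recall what is known. In periodic media, pinning and depinning for a semilinear model were studied by Dirr and Yip \cite{DY}. Lions and Souganidis \cite{LS} homogenized the forced mean curvature flow under a coercivity condition. Caffarelli and Monneau \cite{CM} showed that positivity of the forcing term is enough in the plane, but not in dimension three. For random media with a finite range of dependence, homogenization was proved by Armstrong and Cardaliaguet \cite{AC} under the coercivity condition and by Feldman \cite{Feldman} for positive forcing in the plane. These hypotheses exclude obstacles which can stop the front. Fischer and Ingmanns \cite{FI} obtain quantitative homogenization in the presence of such obstacles, when they are sufficiently sparse.

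As for the transition itself, Dirr, Dondl and Scheutzow \cite{DDS} proved that random obstacles pin a front when the force is small. Depinning for large forces was proved in \cite{CDL,DS1,DS2} for semilinear and lattice models, and Courte, Dondl and Ortiz \cite{CDO} identified the scaling of the pinning force for dilute obstacles. These results leave a gap between the pinned and the ballistic regimes, and for dependent media an unpinned front can indeed have zero velocity \cite{DS2}. Bodineau and Teixeira \cite{BT} gave a finite-size criterion for the positive speed of lattice interfaces, raised the question of an intermediate phase, and excluded it for a planar Lipschitz model related to oriented percolation. To our knowledge, the gap had not been closed for a curvature flow.

In the present paper we close it in the plane, for Poisson obstacles and for all the anisotropies considered in \cite{BR}.

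\subsection{Mathematical setting of the problem}
Let $\mu,a:\mathbb{S}^1\to(0,+\infty)$ be even Lipschitz functions, extended to $\R^2\setminus\{0\}$ by $0$-homogeneity. We consider sets whose boundary moves with outward normal velocity
\[
\mu(\nu)\bigl(-a(\nu)\kappa+g(x)\bigr),
\]
where $\nu$ is the outer normal and $\kappa$ is the curvature, which is nonnegative for convex sets. The corresponding level set equation is
\begin{equation}\label{pde}
\partial_tu=\mu(Du)\bigl(a(Du)\langle D^2u\,\tau,\tau\rangle+g(x)|Du|\bigr)\quad\text{in }\R^2\times(0,+\infty),
\end{equation}
where $\tau$ is a unit vector orthogonal to $Du$. Let $u$ be the viscosity solution with a bounded uniformly continuous initial datum $u_0$. The generalized evolutions of the open set $\Omega=\{u_0>0\}$ and of the closed set $K=\{u_0\ge0\}$ are
\[
O_t(\Omega)=\{u(\cdot,t)>0\}\quad\text{and}\quad X_t(K)=\{u(\cdot,t)\ge0\}.
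\]

\begin{rem}
In dimension two, the flow associated in \cite{BR} with a norm $\mathcal N$ is \eqref{pde} with $\mu$ proportional to $\mathcal N(\tau)$ and $a$ proportional to $\mathcal N(\tau)^{-3}$. Thus every norm is allowed, including the crystalline ones. The choice $\mu=a=1$ gives the forced curve shortening flow.
\end{rem}

The obstacle is an even Lipschitz function $\varphi:\R^2\to[0,+\infty)$ which vanishes outside $B_1$ and is not identically zero. For a locally finite set $\Pi\subset\R^2$ and a driving force $c\in\R$, the forcing term associated with $(c,\Pi)$ is
\begin{equation}\label{forcing}
g=c-f_\Pi,\qquad f_\Pi(x)=\max_{z\in\Pi}\varphi(x-z),\qquad f_\emptyset=0.
\end{equation}
Unless stated otherwise, $\Pi$ is a Poisson point process of intensity $\lambda>0$. No smallness is required of $\varphi$ or $\lambda$.

\subsection{Main results}
Our main theorem describes both sides of the transition.

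\begin{theorem}\label{main}
There exists a deterministic $c_*\in(0,\max\varphi]$ with the following properties.
\begin{enumerate}
\item[(i)] If $c<c_*$, there exist $C,\gamma>0$ such that for each closed set $K\subset\R^2$ and each $x\in\R^2$,
\begin{equation}\label{expdecay}
\PP\bigl(X_t(K)\cap B_1(x)\neq\emptyset\text{ for some }t\ge0\bigr)\le Ce^{-\gamma\dist(x,K)}.
\end{equation}
In particular, almost surely $\bigcup_{t\ge0}X_t(K)$ is bounded for each compact set $K$.
\item[(ii)] If $c>c_*$, there exist a deterministic compact convex set $\W_c$, containing the origin in its interior, and a random radius $R$ with an exponential tail, such that the following holds almost surely. For each bounded open set $\Omega\supset B_R$, each $\eps\in(0,1)$ and all large $t$,
\[
X_t(\ol\Omega)\subset(1+\eps)t\W_c,
\]
and each connected component of $\R^2\setminus O_t(\Omega)$ which meets $(1-\eps)t\W_c$ has diameter at most $\eps t$. In particular, $t^{-1}O_t(\Omega)$ and $t^{-1}X_t(\ol\Omega)$ converge to $\W_c$ in the Hausdorff distance.
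\end{enumerate}
\end{theorem}

The holes allowed in (ii) do occur. Whenever $c<\max\varphi$, large clusters of obstacles are never invaded, and $c_*\to0$ as $\lambda\to0$ (see Remark~\ref{dilute}). For flat fronts we obtain the same threshold in every direction, in spite of the anisotropy.

\begin{cor}\label{flat}
Let $\nu\in\mathbb{S}^1$ and $H=\{x:\langle x,\nu\rangle<0\}$. If $c<c_*$, then almost surely there exists $A<+\infty$ such that
\[
X_t(\ol H)\subset\{x:\langle x,\nu\rangle\le A\ln(2+|x|)\}\quad\text{for all }t\ge0.
\]
If $c>c_*$, then almost surely
\[
\liminf_{t\to+\infty}t^{-1}\sup\{s:s\nu\in O_t(H)\}\ge\max\{s:s\nu\in\W_c\}>0.
\]
\end{cor}

In the isotropic case we identify the large scale motion of an arbitrary initial set.

\begin{theorem}\label{homog}
Assume that $\mu=a=1$ and that $\varphi$ is radial. Then $\W_c=\ol B_{v(c)}$ for a nondecreasing function $v:(c_*,+\infty)\to(0,+\infty)$. Let $c>c_*$ be a point at which $v$ is right-continuous; this excludes at most countably many forces. Then for each nonempty open set $\Omega\subset\R^2$ and each $t>0$, the distance functions from $\eps O_{t/\eps}(\Omega/\eps)$ and from $\eps X_{t/\eps}(\ol\Omega/\eps)$ converge as $\eps\to0+$, locally uniformly in probability, to the distance function from
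\[
\{x\in\R^2:\dist(x,\Omega)\le v(c)t\}.
\]
\end{theorem}

Let us describe the strategy. The usual proofs of sharpness in percolation do not apply directly, because the front advances collectively and not along individual paths. Moreover, a stationary curve blocks the front from one side only, and two such curves can be joined only at a convex corner. Our starting point is that a small area-preserving deformation of the plane does not change the law of $\Pi$, while its effect on stationary fronts is compensated by a small change of $c$ (Lemma~\ref{deform}). We use this twice. If the front crosses thin rectangles with high probability, we shear the crossings. The sheared and the unsheared crossings intersect and form a fence, and hence large discs grow (Proposition~\ref{growth}). Otherwise, thin rectangles contain stationary walls with a probability which does not tend to zero. We then bend the walls into lenses which protect each other's tips, and chains of lenses pin every front (Proposition~\ref{pinning}).

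Several ingredients are borrowed. Applying the Friedgut--Kalai theorem on a torus, after a discretization paid for by a change of parameter, is a device of Bollob\'as and Riordan \cite{BoR}. Lipschitz percolation \cite{DDGHS} was used to construct barriers in \cite{DDS}. The passage from subadditivity to a shape theorem is classical \cite{CD}. The principle that in the plane a connected finger cannot outrun the bulk of the front appears, for positive forcing, in \cite{CM,Feldman}.

We make no claim about the critical force $c=c_*$, the continuity of $v$, rates of homogenization, or higher dimensions.

\section{Preliminaries}

\subsection{Conventions and Notation}
We denote by $B_r(x)$ and $\ol B_r(x)$ the open and the closed disc with center $x$ and radius $r$, and we omit $x$ when $x=0$. The section of $W\subset\R^2\times\R$ at time $t$ is $W_t$. The positive constants $C$ and $\gamma$ may change from line to line. Forcing terms are bounded by $|c|+\max\varphi$ and have Lipschitz constant at most $M=\operatorname{Lip}(\varphi)$. The set of all functions with these bounds is compact under locally uniform convergence, and an event is called open or closed according to this topology.

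For an open set $U\subset\R^2$, we define
\[
\hull(U)=\bigcup\{V:V\subset\R^2\text{ is bounded and open, }\partial V\subset U\}.
\]
This set contains $U$ and is contained in the convex hull of $U$. Each compact subset of $\hull(U)$ lies in a single such $V$. Also, $\hull(\hull(U))=\hull(U)$, since $\partial V\subset V'$ and $\partial V'\subset U$ imply $\partial(V\cup V')\subset U$.

We shall repeatedly use the following consequence of the winding number. Let $(x_1,x_2)$ be affine coordinates. If a closed curve consists of four consecutive paths contained in $\{x_1<-r\}$, $\{x_2>r\}$, $\{x_1>r\}$ and $\{x_2<-r\}$, then it \emph{encloses} $[-r,r]^2$, that is, this set lies in a bounded component of the complement of the curve.

\subsection{Definitions}
\begin{defn}
Let $D\subset\R^2$ be open. An open set $W\subset\R^2\times(0,+\infty)$ is a \emph{superflow in $D$} if $\one_W$ is a viscosity supersolution of \eqref{pde} in $D\times(0,+\infty)$. An open set $U\subset\R^2$ is a \emph{barrier in $D$} if $U\times(0,+\infty)$ is a superflow in $D$. We omit $D$ when $D=\R^2$. A closed set $E\subset\R^2\times[0,+\infty)$ is a \emph{subflow} if $\one_E$ is a viscosity subsolution of \eqref{pde}.
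\end{defn}

In view of \cite[Proposition~2.2]{BG} (see also \cite[Theorem~2.3]{BR}), $U$ is a barrier in $D$ if and only if the following holds. Whenever $x\in D\setminus U$ and $\psi\in C^2$ satisfy $\psi(x)=0$, $D\psi(x)\ne0$ and $\psi\le0$ on $\R^2\setminus U$ near $x$, the normal $\nu$ and the curvature $\kappa$ of $\{\psi>0\}$ at $x$ satisfy
\begin{equation}\label{barrier}
a(\nu)\kappa\ge g(x).
\end{equation}
Two properties follow at once from this description.
\begin{enumerate}
\item[(B1)] Each connected component of a barrier is a barrier.
\item[(B2)] Let $Z_1,\dots,Z_m$ be closed sets such that $\R^2\setminus Z_i$ is a barrier outside a closed set $N_i$. If each $N_i$ lies in the interior of $Z=\bigcup_iZ_i$, then $\R^2\setminus Z$ is a barrier.
\end{enumerate}

Next, we recall some standard facts of the level set theory (see \cite{BSS,CIL,GGIS}).
\begin{enumerate}
\item[(V1)] Being a superflow is a local property, which persists when $g$ is decreased. The interior of any intersection of superflows in $D$ is a superflow in $D$. Let $W^n$ be superflows in $D$ for forcing terms $g_n\to g$. Then their \emph{lower limit}, the set of points having a neighborhood contained in $W^n$ for all large $n$, is a superflow in $D$ for $g$.
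\item[(V2)] Let $E$ be a subflow, and let $W$ be relatively open in $\R^2\times[0,+\infty)$ and a superflow for $t>0$. If $\dist(E_0,\R^2\setminus W_0)>0$, then $E\subset W$. The same holds on a bounded time interval. The sets $X_t(K)$ and $O_t(\Omega)$ are the sections of a subflow and of a superflow. The maps $X_t$ and $O_t$ are semigroups, and are nondecreasing in the initial set and in $g$.
\item[(V3)] Let $\Lambda=\max\mu\,(\max a+|c|+\max\varphi)$. For $r\ge1$, the discs $B_{r+\Lambda t}$ form a superflow. As long as $r-\Lambda t\ge1$, we have $B_{r-\Lambda t}\subset O_t(B_r)$ and $B_{r-\Lambda t}\cap X_t(\R^2\setminus B_r)=\emptyset$.
\end{enumerate}

\subsection{Probabilistic tools}
We shall use three results from percolation theory.
\begin{enumerate}
\item[(P1)] Increasing events of a Poisson process, or of a Bernoulli product measure, are positively correlated (see \cite[Theorem~20.4]{LP}). Consequently, if $E_1,\dots,E_m$ are all increasing or all decreasing, then
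\begin{equation}\label{sqrt}
\max_i\PP(E_i)\ge1-\bigl(1-\PP(E_1\cup\dots\cup E_m)\bigr)^{1/m}.
\end{equation}
\item[(P2)] Let $A\subset\{0,1\}^n$ be increasing and invariant under a transitive group of permutations of the coordinates, and let $\PP_p$ be the Bernoulli product measure. If $\PP_p(A)>\delta$, where $\delta\in(0,1/2)$, then $\PP_q(A)>1-\delta$ for $q\ge p+C\ln(1/2\delta)/\ln n$, where $C$ is an absolute constant \cite[Theorem~2.1]{FK}.
\item[(P3)] For each $d\ge1$ there exist $p(d)<1$ and $C,\gamma>0$ with the following property. Assume that each site of $\Z^2$ is \emph{good} with probability at least $p(d)$, and that sets of sites at distance greater than $d$ are independent. Then for each integer $n\ge1$, with probability at least $1-Ce^{-\gamma n}$, there exist good sites $(i,j(i))$, $|i|\le10n$, such that $n<j(i)\le2n$ and $|j(i+1)-j(i)|\le1$.
\end{enumerate}
For (P3), recall that such a field dominates a product measure with density close to one \cite{LSS}. For the latter there is a $1$-Lipschitz graph of good sites above any given horizontal line, and its height at each point has an exponential tail \cite[Theorem~1]{DDGHS}. It remains to take a union bound over $i$.

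A \emph{frame of size $n$} around the origin consists of four paths of good sites: one as in (P3), and three which have that form after rotations by multiples of $\pi/2$. The four polygonal lines contain a closed curve enclosing $[-n,n]^2$. They also intersect those of any frame of size $2n$. By (P3), a frame of size $n$ exists with probability at least $1-Ce^{-\gamma n}$.

\section{Invasion from a seed}
In this section, we introduce the growth issued from a set which is kept invaded at all times. Then we study its behavior under deformations of the plane.

\subsection{The minimal superflow}
Let $S,D\subset\R^2$ be open. By (V1), there is a smallest superflow in $D$ containing $S\times(0,+\infty)$. We denote its sections by $I_t(S,D)$ and set
\[
I_\infty(S,D)=\bigcup_{t>0}I_t(S,D),\qquad I_t(S)=I_t(S,\R^2).
\]
Competitors will be produced by the following filling rule.
\begin{enumerate}
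\item[(F)] If $W$ is a superflow in $D$ and $A\subset\R^2$ is an open set with $\partial A\cap D\subset W_t$ for all $t>0$, then the sets $W_t\cup A$ form a superflow in $D$.
\end{enumerate}
Indeed, each point of $D\times(0,+\infty)$ has a neighborhood in which the new set either is everything or coincides with $W$.

\begin{lemma}\label{basic}
Let $s,t\in(0,+\infty]$.
\begin{enumerate}
\item[(a)] We have $S\subset I_t(S,D)\subset S\cup D$. This set depends on $g$ only through $g|_D$ and is nondecreasing in $t$, $S$, $D$ and $g$. The set $I_\infty(S,D)$ is the smallest barrier in $D$ containing $S$.
\item[(b)] Each connected component of $I_t(S,D)$ meets $S$.
\item[(c)] If $K$ is compact, the events $\{K\subset I_t(S,D)\}$ and $\{K\subset\hull(I_t(S,D))\}$ are open.
\item[(d)] If $S'$ is bounded and open and $\ol{S'}\subset\hull(I_t(S,D))$, then
\[
\hull(I_s(S',D))\subset\hull(I_{t+s}(S,D)).
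\]
\end{enumerate}
\end{lemma}

\begin{proof}
We write $I_t=I_t(S,D)$.

(a) The set $(S\cup D)\times(0,+\infty)$ is a competitor. For each $h>0$, so is the set with sections $I_{t+h}$, whence $I_t\subset I_{t+h}$. The lower limit of these sets as $h\to+\infty$ is $I_\infty\times(0,+\infty)$, so $I_\infty$ is a barrier in $D$. The other assertions follow from the definition. By compactness, it is enough to prove (b)--(d) for finite times.

(b) Let $I'_t$ be the union of the components of $I_t$ which meet $S$. A compact path in $I_t$ lies in $I_{t'}$ for all $t'$ close to $t$, so $I'$ is open in space-time. Let $\psi$ touch $\one_{I'}$ from below at a point $(x,t)\notin I'$ with $x\in D$. If $x\notin I_t$, then $\psi$ also touches $\one_I$ from below, and the supersolution inequality holds. If $x\in I_t$, then by monotonicity a neighborhood of $x$ is disjoint from $I'_{t'}$ for all $t'\le t$. Hence $D\psi=0$, $D^2\psi\le0$ and $\partial_t\psi\ge0$ at $(x,t)$, and the inequality holds again. Thus $I'$ is a competitor and $I'=I$.

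(c) Let $K\subset I_t$ and $g_n\to g$. The lower limit of the minimal superflows $I^n$ for $g_n$ is a competitor for $g$, so it contains $K\times\{t\}$. Hence $K\subset I^n_t$ for large $n$. The second event is a union of events of the form $\{\partial V\subset I_t\}$.

(d) Choose a bounded open set $V\supset\ol{S'}$ with $\partial V\subset I_t$. By (F), the sets $I_{t+s}\cup V$, $s>0$, form a superflow in $D$ containing $S'$. Therefore $I_s(S',D)\subset I_{t+s}\cup V\subset\hull(I_{t+s})$, and we take hulls.
\end{proof}

\subsection{Small deformations of the medium}
\begin{lemma}\label{deform}
For each $\eps>0$ there exists $\eta>0$, uniform for $c$ in a bounded interval, with the following property. Let $\Psi$ be a $C^2$ diffeomorphism of $\R^2$ with $|D\Psi-\mathrm{Id}|+|D^2\Psi|\le\eta$, and let $\Pi$ be locally finite. If $U$ is a barrier in $D$ for $(c,\Pi)$, then $\Psi(U)$ is a barrier in $\Psi(D)$ for $(c-\eps,\Psi(\Pi))$. Moreover,
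\begin{equation}\label{deformI}
\Psi\bigl(I_\infty^{c,\Pi}(S,D)\bigr)\subset I_\infty^{c+\eps,\Psi(\Pi)}(\Psi(S),\Psi(D)),
\end{equation}
where the superscripts indicate the forcing term.
\end{lemma}

\begin{proof}
We have $\Psi(x)-\Psi(z)=x-z+O(\eta|x-z|)$. Since $\varphi$ is Lipschitz and has compact support,
\[
|f_{\Psi(\Pi)}(\Psi(x))-f_\Pi(x)|\le C\eta\quad\text{for all }x\in\R^2.
\]
Let $\psi$ be a test function for $\Psi(U)$ at $\Psi(x)$, with normal $\nu'$ and curvature $\kappa'$. Then $\psi\circ\Psi$ is a test function for $U$ at $x$. Its normal $\nu$, tangent $\tau$ and curvature $\kappa$ satisfy
\[
\nu'=\nu+O(\eta),\qquad \kappa'=\frac{\det D\Psi(x)}{|D\Psi(x)\tau|^3}\,\kappa+O(\eta).
\]
The coefficient of $\kappa$ is $1+O(\eta)$, and $\kappa\ge g(x)/a(\nu)$, where $g/a$ is bounded. Since $a$ is Lipschitz, we obtain $a(\nu')\kappa'\ge c-f_{\Psi(\Pi)}(\Psi(x))-C\eta$. This proves the first assertion.

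After reducing $\eta$, we can apply it to $\Psi^{-1}$. Thus the preimage of the right-hand side of \eqref{deformI} is a barrier in $D$ for $(c,\Pi)$ which contains $S$, and \eqref{deformI} follows from Lemma~\ref{basic}(a).
\end{proof}

If $\Psi$ preserves area, then $\Psi(\Pi)$ has the same law as $\Pi$. We also note that, since $a$ and $\varphi$ are even, $-U$ is a barrier in $-D$ for $(c,-\Pi)$ whenever $U$ is a barrier in $D$ for $(c,\Pi)$.

\section{The critical force}
In this section, we define $c_*$ through the growth of large discs. We then prove that discs grow as soon as thin rectangles are unlikely to contain a wall.

For $L\ge1$, we define
\[
\G_L=\bigl\{\ol B_{3L}\subset\hull(I_\infty(B_L,B_{5L}))\bigr\},\qquad
c_*=\inf\bigl\{c\in\R:\PP(\G_L)\to1\text{ as }L\to+\infty\bigr\}.
\]
The probability of $\G_L$ is nondecreasing in $c$. Observe that
\begin{equation}\label{positive}
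\G_L\text{ occurs whenever }g>L^{-1}\max a\text{ in }B_{5L}.
\end{equation}
Indeed, let $B_r$ be the largest centered disc contained in $I_\infty(B_L,B_{5L})$. If $r<5L$, then \eqref{barrier} gives $g\le r^{-1}\max a$ at some point of $\partial B_r$, which is impossible. In particular, $c_*\le\max\varphi$.

Given $\nu\in\mathbb{S}^1$, we use orthonormal coordinates $(x_1,x_2)$ with $x_2=\langle x,\nu\rangle$, and for $k\ge1$ we set
\[
Q_k=(-kL,kL)\times(-3L,3L),\qquad Q_k^-=Q_k\cap\{x_2<0\}.
\]
The \emph{wall event} is the closed event
\[
\mathcal B(\nu,k,L)=\bigl\{I_\infty(Q_k^-,Q_k)\subset\{x_2<2L\}\bigr\}.
\]
It is increasing in $\Pi$.

\begin{prop}\label{growth}
Let $c\in\R$ and $k\ge1$. Assume that, for the force $c$ and for each $\nu\in\mathbb{S}^1$, $\PP(\mathcal B(\nu,k,L))\to0$ as $L\to+\infty$. Then $c\ge c_*$.
\end{prop}

\begin{proof}
Fix $\eps>0$. We prove that $\PP(\G_L)\to1$ for the force $c+\eps$. Let us call an event \emph{likely} if its probability tends to one as $L\to+\infty$. We shall only intersect a bounded number of likely events.

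\emph{Step 1: crossings with prescribed ends.}
Fix $\nu$. Choose $\sigma\in(0,1/4)$ such that Lemma~\ref{deform} applies to the shear $\Psi(x)=(x_1+\sigma x_2,x_2)$, and set $\delta=\sigma/10$. By a crossing from $p$ to $q$ we mean a path in the strip $\{L\le x_2\le2L\}$ from a point $(p',L)$ to a point $(q',2L)$, where $|p'-p|\le\delta L$ and $|q'-q|\le\delta L$.

If the wall event fails, then by Lemma~\ref{basic}(b) the set $I_\infty(Q_k^-,Q_k)$ contains a path from $Q_k^-$ to $\{x_2=2L\}$. Hence it contains a crossing from $p$ to $q$ for some $p,q\in\delta L\Z\cap[-kL,kL]$. The number of such pairs does not depend on $L$, and the corresponding events are open and decreasing in $\Pi$. By \eqref{sqrt}, there exist deterministic $p_L,q_L$ for which this event is likely. Set $\ell=q_L-p_L$.

From now on the force is $c+\eps$. Let $K=4k+5$ and $J=I_\infty(Q_K^-,Q_K)$. We use horizontal translations of the above event and of its image under $\Psi$, together with \eqref{deformI} and Lemma~\ref{basic}(a). They show that it is likely that, for each integer $i$ with $|3i\delta|\le2k+4$, the set $J$ contains
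\begin{itemize}
\item a crossing $\alpha_i$ from $3i\delta L$ to $3i\delta L+\ell$, which is connected to $Q_K^-$ inside $J\cap\{|x_1-3i\delta L|<2kL\}$;
\item a crossing $\alpha_i'$ from $3i\delta L$ to $3i\delta L+\ell+10\delta L$.
\end{itemize}

\emph{Step 2: a flat seed advances.}
The path $\alpha'_i$ starts to the left of both $\alpha_{i+1}$ and $\alpha_{i+2}$, and it ends to the right of both. Hence it intersects both. Thus the paths $\alpha_i$ with $|3i\delta|\le2k+3$ are connected to each other inside $J\cap\{x_2\ge L\}$. The first of them is connected to $Q_K^-$ inside $J\cap\{x_1<-L\}$, and the last one inside $J\cap\{x_1>L\}$. Closing the curve inside $Q_K^-$ along the line $\{x_2=-L\}$, we obtain a closed curve in $J$ which encloses $[-L/2,L/2]^2$. Therefore, for each $\nu$, it is likely that
\begin{equation}\label{advance}
\ol B_{L/2}\subset\hull(I_\infty(Q_K^-,Q_K)).
\end{equation}

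\emph{Step 3: a large disc advances.}
Let $\rho\ge10K^2$ be an integer. Choose a finite set $\mathcal V\subset\mathbb{S}^1$, independent of $L$, such that for $r\le3\rho L$ each point of $\partial B_r$ is within distance $L/8$ of $r\mathcal V$. Let $\rho L\le r\le3\rho L$ and $\nu\in\mathcal V$. Since $K^2L^2+(r-L/4)^2<r^2$, the translation by $(r-L/4)\nu$ sends $Q_K^-$ into $B_r$. It also sends $Q_K$ into $B_{5\rho L}$. By \eqref{advance}, it is likely that $\ol B_{L/4}(r\nu)\subset\hull(I_\infty(B_r,B_{5\rho L}))$ for all $\nu\in\mathcal V$, and then
\[
\ol B_{r+L/8}\subset\hull(I_\infty(B_r,B_{5\rho L})).
\]
We use this for $r=\rho L+jL/8$, $0\le j<16\rho$, and apply Lemma~\ref{basic}(d). It follows that $\G_{\rho L}$ is likely. Hence $c+\eps\ge c_*$ for each $\eps>0$, which proves Proposition~\ref{growth}.
\end{proof}

\section{Pinning below the critical force}
In this section, we prove Theorem~\ref{main}(i). A wall stops only the fronts which arrive from one side and do not pass around its ends. Our aim is to assemble walls into sets which resist every front.

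\subsection{Shields and anchors}
\begin{defn}
Let $r,b\ge1$. An \emph{$(r,b)$-shield at $y$} is a compact set $Z$ such that $B_r(y)\subset Z\subset\ol B_{br}(y)$ and $\R^2\setminus Z$ is a barrier. An \emph{anchor} is a closed disc $\ol B_\varrho(y)$ on which $g\le-\varrho^{-1}\max a$.
\end{defn}

The existence of a shield is a closed event, by (V1) and the compactness of the Hausdorff metric. The same argument applies to the lenses and the links defined below.

By \eqref{barrier}, the complement of an anchor is a barrier. If $c<\max\varphi$ and $\varrho$ is large, then $\ol B_\varrho(y)$ is an anchor as soon as $\Pi$ is sufficiently dense in $B_{\varrho+2}(y)$. This has positive probability, whatever the intensity.

\begin{lemma}\label{shield}
Assume that for some $r,b\ge1$ an $(r,b)$-shield at the origin exists with probability at least $p(2b+2)$. Then \eqref{expdecay} holds.
\end{lemma}

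\begin{proof}
We may assume that $x=0$. Call $y\in r\Z^2$ good if there is an $(r,b)$-shield at $y$. This depends only on $\Pi\cap B_{br+1}(y)$, so (P3) applies. Assume that there is a frame of size $n$, and let $Z$ be the union of shields at its sites. Then $Z\subset\ol B_{(11n+b)r}$, and $Z$ contains the polygonal lines of the frame. By (B2) and (B1), the unbounded component $U$ of $\R^2\setminus Z$ is a barrier, and it does not meet $B_1$. If $\dist(0,K)>(11n+b)r$, then (V2) gives $X_t(K)\subset U$ for all $t\ge0$. Taking the largest such $n$, we obtain \eqref{expdecay}.
\end{proof}

\begin{lemma}\label{smallc}
The estimate \eqref{expdecay} holds for all sufficiently small $c>0$.
\end{lemma}

\begin{proof}
Fix $\varrho$ such that anchors of radius $\varrho$ for the force $\frac12\max\varphi$ have positive probability. Choose $r\ge\varrho+1$ so large that, with probability at least $p(22)$, such an anchor is centered within distance $r/10$ of each of the four points $(\pm3r,\pm3r)$. Join consecutive centers by circular arcs of radius $100r$ which are bent towards the origin. If $c\le(100r)^{-1}\min a$, the exterior of this curvilinear quadrilateral is a barrier away from its vertices. If also $c\le\frac12\max\varphi$, then by (B2) the union of the quadrilateral and the four anchors is an $(r,10)$-shield. We conclude by Lemma~\ref{shield}.
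\end{proof}

\subsection{From walls to shields}
\begin{prop}\label{pinning}
Let $c<c_*$. Then there exists $b\ge1$ such that the probability that there is an $(r,b)$-shield at the origin tends to one as $r\to+\infty$. Consequently, \eqref{expdecay} holds.
\end{prop}

\begin{proof}
Fix $\eps>0$ with $c+5\eps<c_*$, and let $\eta$ be given by Lemma~\ref{deform} for the forces in $[c,c_*]$. Fix $\lambda<\lambda'<\lambda''$ such that the lemma applies to the dilation $x\mapsto(\lambda''/\lambda)^{1/2}x$. Let $\beta:\R\to[0,1]$ be smooth and even, with $\beta=1$ on $[-1/2,1/2]$ and $\beta=0$ outside $(-1,1)$. Choose $k\ge6$ with $36\max|\beta'|/k\le\eta/2$.

By Proposition~\ref{growth}, there exist $\nu\in\mathbb{S}^1$, $p_0>0$ and a sequence of scales $L\to+\infty$ along which
\begin{equation}\label{walls}
\PP(\mathcal B(\nu,k,L))\ge p_0\quad\text{for the force }c+4\eps.
\end{equation}
We work along this sequence, in the coordinates associated with $\nu$, and we set $w=kL/2$ and $h=3L$.

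\emph{Step 1: lenses.}
A \emph{lens} centered at the origin is a compact set $Z$ such that
\[
\bigl([-\tfrac w2,\tfrac w2]\times[-6h,6h]\bigr)\cup\bigl([-w,w]\times\{0\}\bigr)\subset Z\subset[-w,w]\times[-7h,7h]
\]
and $\R^2\setminus Z$ is a barrier outside the two segments $\{\pm w\}\times[-h,h]$. We claim that, for large $L$, such a lens exists for the force $c+3\eps$ with probability at least $p_0^2$.

On the wall event, $U=I_\infty(Q_k^-,Q_k)\cup\{x_2<0\}$ is a barrier in $\{|x_1|<2w\}$, and $U\subset\{x_2<2L\}$. The map
\[
\Psi(x)=\bigl(x_1,\,x_2-h-6h\beta(x_1/w)\bigr)
\]
preserves area and, for large $L$, satisfies the hypothesis of Lemma~\ref{deform}. The event that $\Psi^{-1}(\Pi)$ satisfies the wall event in \eqref{walls} is increasing and has probability at least $p_0$. On this event we have a barrier $U^-$ in $\{|x_1|<2w\}$ for $(c+3\eps,\Pi)$ such that
\[
\{x_2<-h-6h\beta(x_1/w)\}\subset U^-\subset\{x_2<-L-6h\beta(x_1/w)\}.
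\]
By central symmetry and (P1), with probability at least $p_0^2$ we have both $U^-$ and a barrier $U^+$ in the same strip such that $-U^+$ satisfies these inclusions. The closures of $U^-$ and $U^+$ are disjoint. Hence $\{|x_1|\le w\}\setminus(U^-\cup U^+)$ is a lens, and the claim is proved.

\emph{Step 2: from positive probability to high probability.}
We define the core and the two tips
\[
P=[-\tfrac{3w}8,\tfrac{3w}8]\times[-5h,5h],\qquad N_\pm=[\pm w-\tfrac w8,\pm w+\tfrac w8]\times[-2h,2h].
\]
A \emph{link} at the origin is a compact set $Z$ with $P\subset Z\subset[-2w,2w]\times[-8h,8h]$ which contains a horizontal segment joining $N_-$ to $N_+$, and whose complement is a barrier outside $N_-\cup N_+$. A lens centered anywhere in $Y=[-w/8,w/8]\times[-h,h]$ is a link at the origin. We claim that, for the intensity $\lambda'$ and the force $c+\eps$, a link at the origin exists with probability tending to one.

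Let $\delta=\eps/M$ and tile the plane by squares of side $\delta$ centered at the points of $\delta\Z^2$. Let $\Pi^\delta$ be the set of centers of the squares which meet $\Pi$. Then
\begin{equation}\label{discrete}
|f_{\Pi^\delta}-f_\Pi|\le\eps\quad\text{in }\R^2.
\end{equation}
The set $\Pi^\delta$ is a Bernoulli field. Its parameter is $p=1-e^{-\lambda\delta^2}$ for the intensity $\lambda$, and $p'=1-e^{-\lambda'\delta^2}>p$ for the intensity $\lambda'$.

Consider a Bernoulli field on the discrete torus of mesh $\delta$ and side $\delta\lceil20w/\delta\rceil$, extended periodically to the plane. Let $A$ be the event that, for the force $c+2\eps$, there is a lens centered at some point of $\delta\Z^2$. This event is increasing and invariant under the translations of the torus. The existence of a lens centered in $Y$ depends only on the sites in a rectangle which embeds in the torus, so its probability is the same on the torus and in the plane. By Step 1 and \eqref{discrete}, $\PP_p(A)\ge p_0^2$. Since $p$ and $p'$ do not depend on $L$, (P2) yields $\PP_{p'}(A)\to1$.

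The torus is covered by a bounded number of translates of $Y$ by vectors of $\delta\Z^2$. By \eqref{sqrt}, the $\PP_{p'}$-probability that there is a lens centered in $Y$ tends to one. Using \eqref{discrete} again, we obtain the claim.

\emph{Step 3: chains of links.}
Let $\Pi'$ have intensity $\lambda'$, and let the force be $c+\eps$. Call $(i,j)\in\Z^2$ good if there is a link at $(iw,jh)$. The fields obtained from this one by the changes of variables $(i,j)\mapsto(i,\pm j\pm i)$ have range of dependence at most $30$. We fix $L$, for the rest of the proof, so that a site is good with probability at least $p(30)$. By (P3), with probability tending to one as $n\to+\infty$, there are four paths of good sites $(i,j(i))$, $|i|\le10n$, with $|j(i+1)-j(i)|\le2$, one in each of the bands
\[
n<\pm(j-i)\le2n,\qquad n<\pm(j+i)\le2n.
\]
Along such a path, the right tip of each link lies in the interior of the core of the next link. Likewise, its left tip lies in the interior of the core of the preceding link.

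It remains to cover the ends of the chains. Since $c+\eps<c_*\le\max\varphi$, we can fix $\varrho>2w+8h$ such that anchors of radius $\varrho$ have positive probability. We add to $\Pi'$ an independent Poisson process of intensity $\lambda''-\lambda'$, which does not destroy any link. The new process alone makes $\ol B_\varrho((iw,jh))$ an anchor with a fixed positive probability, independently for sites which are far enough apart. Conditioning on $\Pi'$, we see that with probability tending to one, each of the four paths has an anchor at a site with $i\le-5n$ and another one at a site with $i\ge5n$.

Let $Z$ be the union of these eight anchors and, for each path, of the links between its two anchored sites, these sites included. Every tip lies in the interior of a core or of an anchor. By (B2), $\R^2\setminus Z$ is a barrier.

Consider the affine coordinates $\xi_\pm=x_2/h\pm x_1/w$. For large $n$, the segments and the cores of each chain contain a path which stays within distance $10$ of its band, and along which the other coordinate ranges over $[-7n,7n]$. These four paths contain a closed curve enclosing $\{|\xi_+|,|\xi_-|\le n/2\}$. By (B1), the complement of the unbounded component of $\R^2\setminus Z$ is a shield which contains $B_{n/C}$ and is contained in $B_{Cn}$, where $C$ does not depend on $n$.

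\emph{Step 4: return to the original intensity.}
We have constructed shields for the force $c+\eps$ and the intensity $\lambda''$. The dilation $x\mapsto(\lambda''/\lambda)^{1/2}x$ turns the intensity into $\lambda$. By Lemma~\ref{deform}, it maps these shields to shields for the force $c$. This proves the first assertion of Proposition~\ref{pinning}, and the second one follows from Lemma~\ref{shield}.
\end{proof}

\section{Large times asymptotics}\label{sec:shape}
In this section, we prove the conclusion of Theorem~\ref{main}(ii) under the assumption
\begin{equation}\label{criterion}
\PP(\G_L)>p(12)\quad\text{for some }L\ge1,
\end{equation}
which holds for each $c>c_*$.

\subsection{Linear growth}
By compactness and \eqref{criterion}, there exists a deterministic $T_0<+\infty$ such that the event
\begin{equation}\label{good}
\ol B_{3L}(y)\subset\hull\bigl(I_{T_0}(B_L(y),B_{5L}(y))\bigr)
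\end{equation}
has probability greater than $p(12)$. We call $y\in L\Z^2$ good if \eqref{good} holds, and we note that (P3) applies. Let $n_y\ge16$ be the smallest power of two such that there is a frame of size $n$ around $y$ for each power of two $n\ge n_y$. We set
\[
R_y=4Ln_y,\qquad S_y=B_{R_y}(y).
\]
The variables $R_y$ are stationary and have exponential tails. Hence, almost surely,
\begin{equation}\label{log}
R_y=O(\ln|y|)\quad\text{as }|y|\to+\infty.
\end{equation}

\begin{lemma}\label{linear}
There exists a deterministic $C$ such that for each $y\in L\Z^2$, each site $z$ of a frame of size $n_y$ around $y$ and each $r\ge R_y$,
\[
\ol B_r(y)\subset\hull(I_{Cr}(B_L(z)))\quad\text{and}\quad\ol B_r(y)\subset\hull(I_{Cr}(S_y)).
\]
\end{lemma}

\begin{proof}
If $z'$ is good and $|z''-z'|\le2L$, then \eqref{good} gives $\ol B_L(z'')\subset\hull(I_{T_0}(B_L(z')))$. Let $n$ be the power of two with $r\le nL<2r$, and consider frames of sizes $n_y,2n_y,\dots,n$ around $y$. Two intersecting polygonal lines of these frames have vertices at distance at most $2L$. Hence $z$ is joined to each site of the last frame by a chain of at most $Cn$ good sites, with steps of length at most $2L$. By Lemma~\ref{basic}(d), $\hull(I_{CnT_0}(B_L(z)))$ contains the polygonal lines of that frame, and therefore the square $y+[-nL,nL]^2$. This proves the first inclusion. The second one follows, since $S_y$ contains $B_L(z)$ for a suitable $z$.
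\end{proof}

Lemma~\ref{linear} starts from a full disc. The next lemma shows that a thin finger of the front is just as effective.

\begin{lemma}\label{finger}
Let $y\in L\Z^2$ and $t>0$. Assume that $I_t(S_0)$ meets $B_L(y)$ and that $S_0\cap B_{2R_y}(y)=\emptyset$. Then $\ol S_y\subset\hull(I_{t+CR_y}(S_0))$, where $C$ is deterministic.
\end{lemma}

\begin{proof}
We use coordinates centered at $y$ and write $n=n_y$ and $I_t=I_t(S_0)$. By Lemma~\ref{basic}(b), $I_t$ contains a path from $B_L(y)$ to $S_0$. We stop it when it first reaches the boundary of $[-3nL,3nL]^2$. The four sides are treated in the same way, so assume that this happens on the upper side. Then $I_t$ contains a path $\Gamma\subset\ol\Sigma\cap\{|x_1|\le3nL\}$ which joins the two sides of the strip
\[
\Sigma=\{nL/2<x_2<3nL\}.
\]
Let $A$ be the component of $\Sigma\setminus\Gamma$ containing $\Sigma\cap\{x_1<-3nL\}$. Then $A\subset\{x_1\le3nL\}$ and $\partial A\cap\Sigma\subset\Gamma\subset I_t$. By (F), the sets $I_{t+s}\cup A$, $s>0$, form a superflow in $\Sigma$.

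Let $z_-$ and $z_+$ be the left and the right end of the upper path of a frame of size $n$ around $y$. Since $B_L(z_-)\subset A$, we have
\[
I_s(B_L(z_-),\Sigma)\subset\Sigma\cap(I_{t+s}\cup A)\quad\text{for all }s>0.
\]
The discs of radius $5L$ around the sites of that path lie in $\Sigma$. By \eqref{good} and Lemma~\ref{basic}(d), for $s=20nT_0$ there is a bounded open set $V\supset\ol B_L(z_+)$ with $\partial V\subset I_s(B_L(z_-),\Sigma)$. In particular, $\ol V\subset\Sigma$. The open set $V\setminus\ol A$ contains $\ol B_L(z_+)$, and
\[
\partial(V\setminus\ol A)\subset(\partial V\setminus A)\cup(\partial A\cap\Sigma)\subset I_{t+s}.
\]
Thus $\ol B_L(z_+)\subset\hull(I_{t+s})$. We conclude by Lemma~\ref{linear} and Lemma~\ref{basic}(d).
\end{proof}

\subsection{The Wulff shape}
\begin{prop}\label{shape}
Assume \eqref{criterion}. There exists a deterministic compact convex set $\W_c$, containing the origin in its interior, such that almost surely, for each $\eps\in(0,1)$ and all large $t$,
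\begin{equation}\label{sandwich}
(1-\eps)t\W_c\subset\hull(I_t(S_0))\subset(1+\eps)t\W_c.
\end{equation}
Furthermore, for all large $t$, each point of $(1-\eps)t\W_c$ belongs to an open set of diameter at most $\eps t$ whose boundary is contained in $I_t(S_0)$.
\end{prop}

\begin{proof}
For $y,z\in L\Z^2$, we define
\[
T(y,z)=\inf\bigl\{t>0:\ol S_z\subset\hull(I_t(S_y))\bigr\}.
\]
By Lemma~\ref{basic}, these variables are measurable and satisfy the triangle inequality. By (V3) and Lemma~\ref{linear},
\begin{equation}\label{Tbounds}
\Lambda^{-1}(|y-z|-R_y)\le T(y,z)\le C(|y-z|+R_y+R_z).
\end{equation}
Each nonzero translation acts ergodically on $\Pi$. By the subadditive ergodic theorem \cite{Kingman}, $T(0,ny)/n$ converges almost surely and in $L^1$ to a constant $m(y)$. The function $m$ is subadditive and homogeneous under positive integers, and $|y|/\Lambda\le m(y)\le C|y|$. Hence it extends to a convex, positively $1$-homogeneous function on $\R^2$. We set $\W_c=\{m\le1\}$.

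By \eqref{Tbounds} and \eqref{log}, almost surely
\[
|T(0,y)-T(0,z)|\le C|y-z|+O\bigl(\ln(2+|y|+|z|)\bigr).
\]
For each $\delta>0$, every large $y$ is within distance $\delta|y|$ of a multiple of one of finitely many lattice vectors. Consequently, almost surely,
\begin{equation}\label{Tasym}
T(0,y)=m(y)+o(|y|)\quad\text{as }|y|\to+\infty.
\end{equation}
Each $x\in\R^2$ belongs to $B_L(y)\subset S_y$, where $y$ is a nearest lattice point. Thus \eqref{Tasym} gives the first inclusion in \eqref{sandwich}. If $x\in I_t(S_0)$ and $|x|$ is large, then Lemma~\ref{finger} gives $T(0,y)\le t+CR_y$, whence $m(x)\le t+o(|x|)$. Since $\W_c$ is convex, the second inclusion follows.

To prove the last assertion, fix a small $\delta>0$. Let $t$ be large, $x\in(1-\eps)t\W_c$ and $t_1=m(x)+\delta t$. By \eqref{sandwich}, there is a bounded open set $V\ni x$ with
\[
\partial V\subset I_{t_1}(S_0),\qquad\ol V\subset(m(x)+2\delta t)\W_c.
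\]
Let $y$ be a lattice point nearest to the point at which $m=m(x)+3\delta t$ on a ray from the origin through $x$. Then $|y-x|\le C\delta t$, and $S_y\cap\ol V=\emptyset$ by \eqref{log}. By (F), the sets $I_{t_1+s}(S_0)\cup(\R^2\setminus\ol V)$ form a superflow. It contains $S_y$, and hence $I_s(S_y)$. By Lemma~\ref{linear} and (V3), for some $s\le C\delta t$ there is an open set $V'\ni x$ of diameter at most $C\delta t$ with $\partial V'\subset I_s(S_y)$. Then
\[
\partial(V\cap V')\subset\partial V\cup(\partial V'\cap\ol V)\subset I_{t_1+s}(S_0).
\]
If $\delta$ is small in terms of $\eps$, then $t_1+s\le t$ and $V\cap V'$ is the required set. All the above conditions on $t$ are uniform in $x$, so Proposition~\ref{shape} is proved.
\end{proof}

\subsection{Releasing the seed}
It remains to compare $I_t(S_0)$ with the generalized evolution, in which nothing is kept invaded.

\begin{lemma}\label{release}
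Assume \eqref{criterion}. There exists a deterministic $C$ such that, with $R=CR_0$, we have $I_t(S_0)\subset O_t(B_R)$ for all $t>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{linear}, for $t_0=C(R_0+2)$ there is a bounded open set $V\supset\ol B_{R_0+2}$ with $\partial V\subset I_{t_0}(S_0)$. By (V3), $\ol V\subset B_{R_0+\Lambda t_0}$. Let $R\ge R_0+2\Lambda t_0$, and let $W$ be the superflow with sections $W_t=O_t(B_R)$. Then $\ol V\subset W_t$ for $t\le t_0$.

Assume that $\ol V\subset W_t$ for all $t\le t_1$, where $t_1\ge t_0$, and set $t_2=t_1+2/\Lambda$. By (V3), $S_0\subset W_t$ for all $t\le t_2$. The set $W\cup(\R^2\times(t_2,+\infty))$ is a superflow, because its characteristic function is the increasing limit of the supersolutions $\min\{1,\one_W+n(t-t_2)_+^2\}$. It contains $S_0\times(0,+\infty)$, and hence
\begin{equation}\label{upto}
I_t(S_0)\subset W_t\quad\text{for all }t\le t_2.
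\end{equation}
In particular, the supersolution $\one_W$ equals $1$ on the parabolic boundary of $V\times(t_1,t_2)$. By the minimum principle, $\ol V\subset W_t$ for all $t<t_2$. Thus we can replace $t_1$ by $t_1+1/\Lambda$, and by induction \eqref{upto} holds for all times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $c<c_*$, the estimate \eqref{expdecay} is given by Proposition~\ref{pinning}. Applying the Borel--Cantelli lemma with $K=\ol B_n$, $n\in\mathbb N$, and $x\in\Z^2$, we obtain the last assertion of (i).

Assume \eqref{criterion}, let $R$ be given by Lemma~\ref{release}, and let $B_R\subset\Omega\subset\ol\Omega\subset B_r$. By Lemma~\ref{release}, (V2), Lemma~\ref{linear} and Lemma~\ref{basic}(d),
\[
I_t(S_0)\subset O_t(\Omega)\subset X_t(\ol\Omega)\subset I_{t+1}(B_r)\subset\hull(I_{t+1+Cr}(S_0)).
\]
The conclusion of (ii) now follows from Proposition~\ref{shape}.

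We have already seen that $c_*\le\max\varphi$. Since the conclusions of (i) and (ii) exclude each other, Lemma~\ref{smallc} gives $c_*>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flat}]
Let $c<c_*$. By \eqref{expdecay} and the Borel--Cantelli lemma, the front meets only finitely many of the discs $B_1(x)$ with $x\in\Z^2$ and $\langle x,\nu\rangle\ge3\gamma^{-1}\ln(2+|x|)$. This gives the first assertion.

Let $c>c_*$, and let $R(y)$ be the radius of Theorem~\ref{main}(ii) for the medium seen from $y$. Almost surely, $B_{R(y)}(y)\subset H$ for some $y\in\Z^2$. By (ii) and monotonicity, for each $\eps\in(0,1)$ and all large $t$, the set $O_t(H)$ meets every segment of length greater than $\eps t$ contained in $(1-\eps)t\W_c$. This gives the second assertion.
\end{proof}

\begin{rem}\label{dilute}
The proof shows that the finite-size condition \eqref{criterion} implies $c\ge c_*$. Given $c>0$, fix $L>1+c^{-1}\max a$. By \eqref{positive}, $\G_L$ occurs whenever $\Pi\cap B_{5L+1}=\emptyset$, so \eqref{criterion} holds for small $\lambda$. Thus $c_*\to0$ as $\lambda\to0$, however strong the obstacles are. For $c_*<c<\max\varphi$ the front grows linearly, although it never enters an anchor which is disjoint from $\ol\Omega$.
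\end{rem}

\section{Homogenization in the isotropic case}
In this section, we assume that $\mu=a=1$ and that $\varphi$ is radial, and we prove Theorem~\ref{homog}. We indicate the force by a superscript. The shape theorem bounds a general front from above only after a localization. The next lemma provides it at the price of a slight increase of the force.

\begin{lemma}\label{local}
Let $c<c'$. There exists a deterministic $\Lambda'$ with the following property. Let $K$ be closed, $\Omega$ be open and $n\ge1$ be an integer. If $x\in X^c_n(K)$ and $(K\cap\ol B_{\Lambda'n}(x))+\ol B_1\subset\Omega$, then $x\in O^{c'}_n(\Omega)$.
\end{lemma}

\begin{proof}
We allow any forcing term $c-f$ with $0\le f\le\max\varphi$ and $\operatorname{Lip}(f)\le M$. Choose $\rho\in(0,1/2]$ with $(3M+1)\rho\le c'-c$. For each $|e|\le1$, the sets $X^c_t(K)+\rho(1+t)e$, $0\le t<2$, form a subflow for the force $c'$. Hence so does their union over $e$. By (V2),
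\begin{equation}\label{margin}
\dist(K,\R^2\setminus\Omega)\ge2\rho\quad\Longrightarrow\quad X^c_1(K)+\ol B_{2\rho}\subset O^{c'}_1(\Omega).
\end{equation}

We claim that there exists $\Lambda'$ such that
\begin{equation}\label{onestep}
x\in X_1^c(K),\quad(K\cap\ol B_{\Lambda'}(x))+\ol B_{2\rho}\subset\Omega\quad\Longrightarrow\quad\ol B_{2\rho}(x)\subset O_1^{c'}(\Omega).
\end{equation}
Otherwise, there are counterexamples $f_j,K_j,\Omega_j$ with $x=0$ and $\Lambda'=j$. Along a subsequence, the functions $f_j$ and the initial data $-\min\{1,\dist(\cdot,K_j)\}$ and $\min\{1,\dist(\cdot,\R^2\setminus\Omega_j)\}$ converge locally uniformly. The limits correspond to some $f$, $K$ and $\Omega$ with $\dist(K,\R^2\setminus\Omega)\ge2\rho$. By stability and uniqueness, the viscosity solutions also converge locally uniformly. Hence $0\in X^c_1(K)$ and $\ol B_{2\rho}\not\subset O^{c'}_1(\Omega)$, which contradicts \eqref{margin}.

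The lemma follows by applying \eqref{onestep} $n$ times and using the semigroup property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homog}]
The equation and the law of $g$ are invariant under rotations, so $\W_c$ is a disc. Its radius $v(c)$ is nondecreasing by (V2). Fix $c'>c$ and $\delta>0$, and set $v'=v(c')$.

\emph{Step 1: expanding discs.}
Let $k>0$ and $s=(k+\delta/2)n/v'$. By \eqref{sandwich} for the force $c'$, almost surely $\ol B_{kn+1}\subset\hull(I_s(S_0))$ for large $n$. By (V2), Lemma~\ref{basic}(d) and \eqref{sandwich} again, for large $n$,
\begin{equation}\label{discs}
O^{c'}_n(B_{kn})\subset I_{n+1}(B_{kn+1})\subset\hull(I_{s+n+1}(S_0))\subset B_{(k+v'+\delta)n}.
\end{equation}
By stationarity, the inclusion of the first set in the last one holds with probability tending to one around any deterministic center, which may depend on $n$.

\emph{Step 2: shrinking holes.}
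We claim that there exists $k_0$ such that for each fixed $k\ge k_0$, with probability tending to one as $n\to+\infty$,
\begin{equation}\label{holes}
X^c_n(\R^2\setminus B_{kn})\subset\R^2\setminus B_{(k-v'-2\delta)n}.
\end{equation}
Let $x\in B_{kn}$ belong to the left-hand side. By (V3), $|x|\ge(k-\Lambda)n$. Hence $|x-kne|\le(\Lambda+1)n$ for some $e$ in a finite subset of $\mathbb{S}^1$ which does not depend on $n$ or $x$. Set $\Lambda''=\Lambda+\Lambda'+1$. If $z\in\ol B_{\Lambda'n}(x)\setminus B_{kn}$, the parallelogram identity gives
\[
|z-2kne|^2=2|z-kne|^2+2k^2n^2-|z|^2\le\bigl(k^2+2(\Lambda'')^2\bigr)n^2.
\]
For $k_0$ and $n$ large, it follows that $\ol B_1(z)\subset B_{(k+\delta)n}(2kne)$. By Lemma~\ref{local}, $x\in O^{c'}_n(B_{(k+\delta)n}(2kne))$. By Step 1, with probability tending to one, this set is contained in $B_{(k+v'+2\delta)n}(2kne)$ for each of the finitely many $e$. Then $|x|\ge(k-v'-2\delta)n$, which proves \eqref{holes}.

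\emph{Step 3: conclusion.}
Fix $y\in\R^2$ and set $d=\dist(y,\Omega)$. Assume first that $d>(v'+3\delta)t$. Choose an integer $l$ with $l\delta\ge k_0$, and let $n=\lfloor t/(\eps l)\rfloor$. We apply \eqref{holes} around $y/\eps$ successively with
\[
k=ld/t-j(v'+2\delta),\qquad j=0,\dots,l-1,
\]
and we use (V3) for the remaining time, which is at most $l$. With probability tending to one as $\eps\to0+$, this yields
\[
\dist\bigl(y,\eps X^c_{t/\eps}(\ol\Omega/\eps)\bigr)\ge\bigl(d-(v'+3\delta)t\bigr)_+.
\]
If $d\le(v'+3\delta)t$, the same inequality is trivial.

Conversely, choose $z\in\Omega$ with $|y-z|<d+\delta$. The set $\Omega/\eps$ contains a disc around $z/\eps$ whose radius tends to infinity. By stationarity and Theorem~\ref{main}(ii), with probability tending to one, each point of $\ol B_{v(c)t}(z)$ is within distance $\delta$ of $\eps O^c_{t/\eps}(\Omega/\eps)$. Then
\[
\dist\bigl(y,\eps O^c_{t/\eps}(\Omega/\eps)\bigr)\le(d-v(c)t)_++2\delta.
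\]
Now let $\delta\to0+$ and $c'\to c+$, so that $v'\to v(c)$. Since $O^c_{t/\eps}(\Omega/\eps)\subset X^c_{t/\eps}(\ol\Omega/\eps)$, both distances converge in probability to $(d-v(c)t)_+$. Distance functions are $1$-Lipschitz, so the convergence is locally uniform in $y$. This proves Theorem~\ref{homog}.
\end{proof}

\end{document}
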